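# Embedded stable minimal disks that are not proper or lack Euclidean volume growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colding and Minicozzi proved that a complete embedded minimal surface of finite topology in $\mathbb R^3$ is proper. We show that the analogous statement in $\mathbb R^{n+1}$ is false for every $n\ge7$, even for stable hypersurfaces that are diffeomorphic to $\mathbb R^n$ and have bounded curvature. For large $n$ we also construct a properly embedded stable minimal hypersurface, diffeomorphic to $\mathbb R^n$, whose volume grows like $\rho^n\log\rho$. Both examples are graphs along the orbits of a rotation, following an idea of Hoffman and White.

## 1. Introduction

### Properness

The strong form of the embedded Calabi–Yau problem asks when a complete embedded minimal hypersurface $M^n\subset\mathbb R^{n+1}$ must be proper. The main known results are these.

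- For $n=2$, $M$ is proper if it has finite topology (Colding–Minicozzi [CM1]) or bounded curvature (Rosenberg [R]).
- For $n=3$, $M$ is proper if it has bounded curvature and $b_2(M;\mathbb Z_2)<\infty$ (Aryan–McWeeney–Tinaglia [AMT]).
- For every $n\ge3$ there are nonproper examples (Aryan–McWeeney [AM]). They have infinite topology and unbounded curvature.

This leaves open whether the theorems of [CM1], [R] and [AMT] extend to all dimensions. None of them does.

**Theorem A.** *There is a complete, embedded, two-sided, stable minimal hypersurface $M\subset\mathbb R^8$, diffeomorphic to $\mathbb R^7$, that is not proper. It satisfies $|A|\le C/(1+|x|)$, and $\overline M\setminus M$ is a nonflat minimal hypersurface diffeomorphic to $S^1\times\mathbb R^6$.*

*Hence, for every $n\ge7$, the product $M\times\mathbb R^{n-7}$ is a complete, embedded, stable, nonproper minimal hypersurface in $\mathbb R^{n+1}$ that has bounded curvature and is diffeomorphic to $\mathbb R^n$.*

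For stable hypersurfaces the dimension is optimal. Complete two-sided stable minimal hypersurfaces are hyperplanes when $n\le6$: see [FS, dCP, P] for $n=2$, [CL, CLMS, Ma] for $n=3,4,5$, and the recent preprint [HLW] for $n=6$.

### Volume growth

Area-minimizing boundaries have Euclidean volume growth, meaning $\operatorname{Vol}(M\cap B_\rho)\le C\rho^n$. Does the same hold for connected, properly embedded, stable minimal hypersurfaces?

It does for $n\le6$, by the results just quoted. It also holds in all dimensions if the height grows sublinearly [CM2]. Colding, Martín and Minicozzi [CMM] constructed properly embedded stable surfaces with rapid area growth, but in codimension two. In codimension one, the product of a helicoid with a Euclidean factor grows too fast, but it is unstable. We show that the answer is no.

**Theorem B.** *There is $n_0$ such that for every $n\ge n_0$ there is a properly embedded, two-sided, stable minimal hypersurface $M\subset\mathbb R^{n+1}$, diffeomorphic to $\mathbb R^n$, with*
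$$c\,\rho^n\log\rho\le \operatorname{Vol}(M\cap B_\rho)\le C\rho^n\log\rho\qquad\text{for all large }\rho .$$
*Moreover, $|A|\le C/(1+|x|)$, and $M\cap B_\rho$ is an $n$-disk for every $\rho>0$.*

Here $B_\rho$ is centered at the origin. Rescaling gives stable minimal $n$-disks, properly embedded in $B_1$, with arbitrarily large volume in $B_{1/2}$. So such disks satisfy no a priori interior area bound.

We do not compute $n_0$. We also do not decide whether finite topology alone implies properness when $3\le n\le6$.

### Method

Hoffman and White [HW1] constructed minimal disks in a solid cylinder of $\mathbb R^3$ whose rotated copies foliate the complement of the axis. Such surfaces are called $\theta$-graphs in [HW2]. They are embedded and stable however much they wind, and they can be doubled across the axis.

We construct complete $\theta$-graphs that wind around the minimal cone over $S^1\times S^{n-2}$. For $n\ge7$ this cone is strictly stable, so its universal cover carries positive Jacobi fields $e^{\pm k\theta}|x|^{-\gamma}$ for small $k>0$. These fields suggest the global barriers below, which we use in the spirit of [BDG]. In Theorem B the graph is doubled, and the stability of the double needs a separate argument.

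## 2. Minimal $\theta$-graphs

Let $n\ge3$. Write $x=(z,y)\in\mathbb C\times\mathbb R^{n-1}$, $z=re^{i\theta}$ and $s=|y|$. Let $\Pi=\{(r,y):r>0\}$. We write $D$ for the Euclidean gradient in $(r,y)$, $\bar\nabla$ for the ambient gradient, and $\nabla,\Delta$ for the intrinsic operators of a hypersurface. The notation $a\asymp b$ means $C^{-1}b\le a\le Cb$.

The *$\theta$-graph* of a smooth function $u$ on an open set $\Omega\subset\Pi$ is the image of
$$\iota(r,y)=(re^{iu(r,y)},y).$$
This map is an embedding, since $(z,y)\mapsto(|z|,y)$ inverts it. The induced metric is $dr^2+dy^2+r^2du^2$. The volume element is $W=\sqrt{1+r^2|Du|^2}$, and a unit normal is
$$\nu=W^{-1}(e_\theta-rDu)=W^{-1}\big(i(1+iru_r)e^{iu},\,-rD_yu\big).\tag{2.1}$$
The divergence of $\nu$ is $-Qu/r$, where
$$Qu=\operatorname{div}_{r,y}\big(r^2Du/W\big).$$
So the graph is minimal exactly when $Qu=0$, and we then call $u$ a *solution*. Expanding gives
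$$r^{-2}W^3Qu=\mathcal Ku+r^2\mathcal Hu,\tag{2.2}$$
where
$$\mathcal Ku=\operatorname{tr}D^2u+\frac{2u_r}r,\qquad \mathcal Hu=|Du|^2\Big(\operatorname{tr}D^2u+\frac{u_r}r\Big)-D^2u(Du,Du).$$

The operator $Q$ is elliptic and does not involve $u$ itself, so it obeys the comparison principle. Solutions are preserved by adding constants, by dilations of $(r,y)$, and by isometries of the $y$ variable.

On a minimal $\theta$-graph, $\partial_\theta\cdot\nu=r/W$ is a positive Jacobi field. Hence **every minimal $\theta$-graph is stable** [FS].

We will also use the following standard fact.

> **Graph criterion.** Suppose that $M$ is complete and minimal, and that $\nu\cdot e\ge c>0$ on the intrinsic ball of radius $\rho$ about $x_0$, for a fixed unit vector $e$. Then $|A|(x_0)\le C(n,c)/\rho$.

Indeed, that ball contains a graph of bounded gradient over a disk of radius comparable to $\rho$, and interior estimates apply.

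The next lemma is a form of Korevaar's gradient estimate [K]. In it, ambient functions may be defined on the universal cover of $\{z\ne0\}$.

**Lemma 2.1.** *Let $K$ be a compact subset of a hypersurface. Let $Y$ be a vector field such that $J=Y\cdot\nu$ satisfies $J>0$ and $\Delta J\le0$. Let $h$ be a smooth ambient function with $h\le0$ on $\partial K$, and suppose that on $K$*
$$h\le1,\qquad |Y|,\ |\bar\nabla h|,\ |\Delta h|\le B,\qquad |Yh|\ge 1/B .$$
*Then $J\ge c(B)>0$ on $K\cap\{h\ge\frac12\}$.*

*Proof.* Let $\kappa=4B^5$, and assume that $K\cap\{h\ge\frac12\}$ is nonempty. Then $(e^{\kappa h}-1)/J$ has a positive maximum at an interior point of $K$. At that point $\Delta e^{\kappa h}\le0$, so $\kappa|\nabla h|^2\le B$ and $|\nabla h|\le1/(2B^2)$. Since $1/B\le|Yh|\le B|\nabla h|+BJ$, we get $J\ge1/(2B^2)$ there. The maximum is therefore at most $2B^2e^\kappa$, which proves the lemma. ∎

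**Lemma 2.2.** *Let $0<b\le\frac12$ and $\Theta>0$. Suppose that a solution $u$ has oscillation at most $\Theta$ on*
$$\{|r-r_0|\le br_0,\ |y-y_0|\le b\sqrt n\,r_0\}.$$
*Then $W(r_0,y_0)\le C(b,\Theta)$. The constant is independent of $n$.*

*Proof.* Scale so that $r_0=1$. Apply Lemma 2.1 on the graph over this set, with $Y=\partial_\theta$ and
$$h=1-\frac{(r-1)^2}{b^2}-\frac{|y-y_0|^2}{nb^2}-\frac{\theta-\min u}{2\Theta}.$$
On a minimal hypersurface, $\Delta$ is the tangential trace of the ambient Hessian. Hence $|\Delta r|\le1/r$, $|\Delta\theta|\le1/r^2$ and $0\le\Delta|y-y_0|^2\le2n$. So $B$ depends only on $b$ and $\Theta$. ∎

Together with interior elliptic estimates [GT], Lemma 2.2 shows that locally bounded families of solutions are precompact in $C^\infty_{\rm loc}$.

**Proposition 2.3.** *Let $u_-\le u_+$ be smooth on $\Omega\subset\Pi$, with $Qu_-\ge0\ge Qu_+$. There is a solution $u$ on $\Omega$ with $u_-\le u\le u_+$ and the following properties.*

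1. *Let $t>0$ and $c\in\mathbb R$. If $t\Omega\subset\Omega$ and $u_-(t\,\cdot)+c\ge u_-$, then $u(t\,\cdot)+c\ge u$.*
2. *Suppose that each nonempty slice $\{y:(r,y)\in\Omega\}$ is $\mathbb R^{n-1}$ or a ball centered at $0$. If $u_-$ is a function of $(r,s)$ that is nonincreasing in $s$, then so is $u$.*

*Proof.* We use Perron's method. Call a ball $U\Subset\Omega$ *small* if its radius is less than half the $r$-coordinate of its center. The hypersurface obtained by rotating $\partial U$ is then mean convex.

In a flat ambient space, the Dirichlet problem for minimal Killing graphs with smooth boundary data is solvable on smooth bounded domains with mean convex Killing cylinder [DHL]. Thus $Qu=0$ is solvable on small balls with smooth data. By comparison and compactness, it is also solvable with continuous data.

Call a continuous function $v$ a *supersolution* if, on every small ball, each solution lying below $v$ on the boundary lies below $v$ inside. This class is closed under taking the minimum of two functions. It is also closed under replacing $v$ in a small ball by the solution with the same boundary values, and this replacement preserves the inequality $v\ge u_-$. The usual Perron argument shows that
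$$u=\inf\{v: v\text{ is a supersolution and }v\ge u_-\}$$
is a solution, and $u_-\le u\le u_+$.

Statement 1 holds because $u(t\,\cdot)+c$ is admissible in this infimum.

For statement 2, the definition shows that $u$ is $O(n-1)$-invariant. Fix $d>0$, and let $y^*$ be the reflection of $y$ in $\{y_1=d\}$. On $\Omega\cap\{y_1\ge d\}$ we have $|y^*|\le|y|$. So $u^*(r,y)=u(r,y^*)$ is defined there, and $u^*\ge u_-$. By comparison, the function equal to $\min(u,u^*)$ for $y_1\ge d$ and to $u$ elsewhere is an admissible supersolution. Hence $u\le u^*$ for $y_1\ge d$. As $d>0$ is arbitrary, $u_s\le0$. ∎

**Lemma 2.4 (doubling).** *Let $u$ be a solution on $\Pi$ that is bounded on bounded sets. Then $u$ extends to a smooth function on $\mathbb R\times\mathbb R^{n-1}$ that is even in $r$. The extended map $\iota:\mathbb R^n\to\mathbb R^{n+1}$ is a proper minimal embedding with $|\iota(r,y)|=|(r,y)|$.*

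*Proof.* By Lemma 2.2, $W$ is bounded on bounded sets. For $\eta\in\mathbb R^3$ put $\hat u(\eta,y)=u(|\eta|,y)$. Away from $\{\eta=0\}$, the equation $Qu=0$ reads
$$\operatorname{div}_{\eta,y}(W^{-1}D\hat u)=0,\qquad W=\sqrt{1+|\eta|^2|D\hat u|^2}.\tag{2.3}$$
Locally $|D\hat u|\le C/|\eta|$. Hence $\hat u\in H^1_{\rm loc}$, and the flux through $\{|\eta|=\epsilon\}$ is locally $O(\epsilon)$. So (2.3) holds weakly everywhere. By the De Giorgi–Nash theorem, $\hat u$ is locally $C^\gamma$ for some $\gamma\in(0,1)$.

On a ball of radius $r/2$ about $(r,y)$, rescaled to unit size, $u$ has bounded gradient. Interior estimates therefore bound its derivatives by its oscillation:
$$r|Du|+r^2|D^2u|\le Cr^\gamma.$$
Thus $|W-1|\le Cr^\gamma$ and $|DW|\le Cr^{\gamma-1}$, so $W$ is $C^\gamma$ across $\{\eta=0\}$. Schauder theory gives $\hat u\in C^{1,\gamma}$. Since (2.3) is a smooth quasilinear elliptic equation, $\hat u$ is smooth. Restricting to $\eta=(r,0,0)$ gives the extension.

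The extended map $\iota$ is an immersion because $W\ge1$. It is injective because $u$ is even in $r$, and proper because it preserves norms. It is minimal for $r<0$ by symmetry, and at $r=0$ by continuity. ∎

## 3. Proof of Theorem A

In this section $n=7$.

### 3.1. The limit leaf

The hypersurface $\Sigma=\{r=f(s)\}$ is minimal when $f=f(\tau)$ solves
$$\frac{f''}{1+f'^2}+\frac{5f'}\tau-\frac1f=0,\qquad f(0)=1,\quad f'(0)=0.\tag{3.1}$$
A local solution is obtained by contraction from
$$\tau^5f'=\int_0^\tau t^5\Big(\frac{1+f'^2}f-\frac{5f'^3}t\Big)dt .$$
It has $f''(0)=1/6$, and $f(|y|)$ is smooth by elliptic regularity. The hypersurface $\Sigma$ is the known Hardt–Simon leaf on one side of the cone $\{s^2=5r^2\}$; see [HS, L]. We prove the facts about it that we need.

For $\tau>0$ define
$$P=\frac{\tau f'}f,\qquad p=1-P,\qquad V=\frac{\tau}{ff'},\qquad \chi=\frac{V-5}{p},$$
$$\mu=P\Big[1+\Big(1+\frac PV\Big)\chi\Big],\qquad m=5+3P-2\mu-\frac{3P(V-5)}V .$$

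**Lemma 3.1.** *The function $f$ exists on $[0,\infty)$. For $\tau>0$,*
$$0<P<1,\qquad 5<V<7,\qquad P\le\mu\le3P,\qquad m\ge2,$$
$$p+|V-5|+|\mu-3|+|m-2|\le C(1+\tau)^{-1/2}.$$

*Proof.* Let a dot denote $\tau\,d/d\tau$. Since $f'^2=P/V$, equation (3.1) gives
$$\dot p=-\mu p,\qquad \dot V=Vp-(V+P)(V-5),$$
and hence
$$\dot\chi=V(1-\chi)+P\Big(1+\frac PV\Big)\chi^2 .$$
As $\tau\to0$ we have $P\downarrow0$, $V\to6$ and $\chi\to1$.

The region $\{0<P<1,\ 0<\chi<5/3\}$ is forward invariant. Indeed, in this region $5<V<7$ and $P\le\mu\le3P$. So $P$ increases, and $p$ cannot vanish at finite $\tau$. At $\chi=0$ we have $\dot\chi>0$. At $\chi=5/3$ we have
$$\dot\chi<-\tfrac{10}3+\tfrac65\cdot\tfrac{25}9=0 .$$
In particular $f'^2<1/5$, so the solution is global. Also,
$$m\ge5-3P-\tfrac35\chi p\ge 2+2p .$$

From $\dot p\le-p(1-p)$ we get $p=O(1/\tau)$. Therefore, for $\tau\ge2$,
$$\dot\chi=\tfrac65\big(\tfrac53-\chi\big)\big(\tfrac52-\chi\big)+O(p)\ge\big(\tfrac53-\chi\big)-C/\tau .$$
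It follows that $0<\frac53-\chi\le C\tau^{-1}\log\tau$, which gives the remaining estimates. ∎

We have $(\tau/f)'=p/f>0$ and $\tau^2/f^2=PV\to5$. Hence the equation $r=wf(s/w)$ defines a smooth function $w>0$ on $\{s<\sqrt5\,r\}$, homogeneous of degree one. Put
$$\Omega=\{w>1\}=\{(r,y):r>f(|y|)\}\cong\mathbb R^7 .$$
On $\Omega$ define
$$\xi=\log(w^3-1),\qquad \tau=s/w,\qquad \ell=\sqrt{w^2+s^2},\qquad \zeta=(w/\ell)^{1/2}=(1+\tau^2)^{-1/4}.$$
The error terms in Lemma 3.1 are then $O(\zeta)$.

### 3.2. Barriers

For small $k>0$, let $\delta=O(k^2)$ be the small positive root of
$$\delta-\delta^2=6k^2.$$
Set
$$u_\pm=\frac1k\big(\xi+\delta\log\ell\big)\pm\zeta .\tag{3.2}$$

**Lemma 3.2.** *If $k$ is small enough, then on $\Omega$*
$$Qu_-\ge0\ge Qu_+,\qquad \partial_su_-\le0,\qquad (r\partial_r+s\partial_s)u_-\ge1 .$$

*Proof.* By continuity we may assume $s>0$. All constants in this proof are independent of $k$.

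*Coordinates.* Use $(\xi,s)$ as independent variables, and write $r=g(\xi,s)=wf(s/w)$. For each $\xi$, the function $g(\xi,\cdot)$ solves the differential equation in (3.1). We have $g\asymp\ell$ and
$$g_s=\frac s{Vg},\qquad g_{ss}=\frac{(1+g_s^2)(V-5)}{Vg},\qquad \frac{1+g_s^2}{g^2}=\frac{6+O(\zeta)}{\ell^2}.$$
Put $b=1-w^{-3}\in(0,1)$, so that $w_\xi=wb/3$ and $b_\xi=b(1-b)$. Let $j=g_\xi=gpb/3>0$. Then
$$\frac j\ell=O(\zeta),\qquad \frac{j_s}j=\frac{P-\mu}s=O(\ell^{-1}),\qquad \frac{j_\xi}j=1+\frac b3(p+\mu-3)=1+O(\zeta).\tag{3.3}$$
The middle estimate uses $|P-\mu|\le2P=2s^2/(Vg^2)$. Substitution also gives the identity
$$\frac{2sj_s}j-\frac{2sg_sg_{ss}}{1+g_s^2}+5(1+g_s^2)=m.\tag{3.4}$$

*The barriers as graphs $r=F(\theta,s)$.* The $\theta$-graph of $u_\pm$ is given by $k\theta=\xi+G$, where $G=\delta\log\ell\pm k\zeta$. Since $\partial_\xi\log\ell=b\zeta^4/3$, we have
$$|G_\xi|+|G_{\xi\xi}|+\ell|G_{\xi s}|\le Ck\zeta,\qquad |G_s|\le \frac{Cks}{\ell^2},\qquad |G_{ss}|\le \frac{Ck}{\ell^2}.$$
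For small $k$ we can therefore solve for $\xi=\Xi(\theta,s)$. Implicit differentiation gives
$$\Xi_s=-G_s+O(k^2\zeta s/\ell^2),\qquad \Xi_{ss}=-G_{ss}+O(k^2\zeta/\ell^2),$$
$$\Xi_\theta=k+O(k^2\zeta),\qquad \Xi_{\theta\theta}=O(k^3\zeta),\qquad \Xi_{\theta s}=O(k^2\zeta/\ell).$$
The graph is thus $r=F(\theta,s):=g(\Xi,s)$, where
$$F_s=g_s+j\Xi_s,\qquad F_{ss}=g_{ss}+2j_s\Xi_s+j_\xi\Xi_s^2+j\Xi_{ss},$$
$$F_\theta=O(kj),\qquad F_{\theta s}=O(kj/\ell),\qquad F_{\theta\theta}=k^2j\,(1+O(\zeta)).$$

*Mean curvature.* Put $\omega=F_\theta/F$. Since $u_\pm$ increases with $r$, the normal $-\nu$ is the unit vector along $\bar\nabla(r-F)$. Computing its divergence shows that $Qu_\pm$ is a negative multiple of
$$\mathcal N=\frac{(1+\omega^2)F_{ss}-2\omega F_sF_{\theta s}/F+(1+F_s^2)F_{\theta\theta}/F^2-\omega^2/F}{1+F_s^2+\omega^2}+\frac{5F_s}s-\frac1F .$$
As $\omega=O(kj/\ell)$,
$$\mathcal N=\frac{F_{ss}}{1+F_s^2}+\frac{5F_s}s-\frac1F+\frac{F_{\theta\theta}}{F^2}+O(k^2j^2/\ell^3).$$
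Expand the first term about $(g_s,g_{ss})$. The increments are $O(kj/\ell)$ and $O(kj/\ell^2)$, so the quadratic remainder is again $O(k^2j^2/\ell^3)$. Using the equation for $g$ together with (3.3) and (3.4), we obtain
$$\frac{1+g_s^2}j\,\mathcal N=\Xi_{ss}+\frac ms\Xi_s+\Xi_s^2+\frac{6k^2}{\ell^2}+O\Big(\frac{k^2\zeta}{\ell^2}\Big).$$

Let $L=\partial_s^2+(m/s)\partial_s$, acting at fixed $\xi$. By Lemma 3.1 and the identity $s^2/\ell^2=1-\zeta^4$,
$$L\log\ell=\frac{1+m-2s^2/\ell^2}{\ell^2}=\frac{1+O(\zeta)}{\ell^2},$$
$$L\zeta=-\frac\zeta{2\ell^2}\Big(1+m-\frac{5s^2}{2\ell^2}\Big)\le-\frac{\zeta}{4\ell^2}.$$
Also $\Xi_s^2=\delta^2/\ell^2+O(k^2\zeta/\ell^2)$. Hence
$$\frac{1+g_s^2}j\,\mathcal N=\frac{\delta^2-\delta+6k^2}{\ell^2}\mp kL\zeta+O\Big(\frac{k^2\zeta}{\ell^2}\Big).$$
The first term vanishes by the choice of $\delta$. For small $k$ the second term dominates the third. Thus $\pm\mathcal N>0$, that is, $\pm Qu_\pm<0$.

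*Monotonicity.* Return to the variables $(r,s)$. Since $g_s/j\ge cs/\ell^2$, for small $k$ we have
$$k\,\partial_su_-=-(1+G_\xi)\,g_s/j+G_s\le0 .$$
By homogeneity, $k(r\partial_r+s\partial_s)u_-=3/b+\delta\ge3$. ∎

### 3.3. The hypersurface

Fix such a $k$. Proposition 2.3 gives a solution $u=u(r,s)$ on $\Omega$ with
$$u_-\le u\le u_+,\qquad u_s\le0,\qquad ru_r+su_s\ge1.\tag{3.5}$$
The last inequality comes from statement 1, with $t\ge1$ and $c=-\log t$.

The $\theta$-graph $M$ of $u$ is embedded, two-sided, minimal, stable and diffeomorphic to $\mathbb R^7$.

**Completeness.** By (3.2), $u\to-\infty$ at every point of $\partial\Omega$. So the ordinary graph of $u$ is closed in $\mathbb R^7\times\mathbb R$, and the metric $dr^2+dy^2+du^2$ is complete. Since $r>1$ on $\Omega$, the metric of $M$ is at least as large.

**Nonproperness.** For each $y$, the curve $r\mapsto re^{iu(r,y)}$ accumulates on the whole circle $|z|=f(|y|)$ as $r\downarrow f(|y|)$. Thus $\overline M\setminus M=\Sigma\cong S^1\times\mathbb R^6$. In particular, $M$ is not proper.

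**Curvature.** Note that $|x|\asymp r>1$ on $M$. By (3.5), $ru_r\ge1+s|u_s|$. Where $s\ge r/2$, this gives $W\le\sqrt6\,ru_r$, so
$$-\nu\cdot e_r\ge1/\sqrt6\qquad\text{on }M\cap\{s\ge r/2\}.\tag{3.6}$$

Now let $x_0=\iota(r_0,y_0)$ with $|y_0|\le r_0$, and put $\theta_0=u(r_0,y_0)$. On $\{s\le2r\}$ the quantity $\tau$ is bounded, so $w\asymp\ell\asymp r$. By (3.2), $1+e^{ku}\asymp r^{3+\delta}$ there. Hence
$$K=\iota\big(\{s\le2r,\ |u-\theta_0|\le1\}\big)$$
is compact, and $r\asymp r_0$ on $K$, uniformly in $x_0$.

Scale so that $r_0=1$. For $Y=-x$, the Jacobi field $Y\cdot\nu=r(ru_r+su_s)/W$ is positive. Apply Lemma 2.1 with
$$h=1-(\theta-\theta_0)^2-\frac{s^2}{4r^2}-c_1\log\frac r{\min_Kr},$$
where the uniform constant $c_1>0$ is so small that $h(x_0)\ge\frac12$. Here $Yh=c_1$. We conclude that
$$-\nu\cdot x\ge c|x|\qquad\text{on }M\cap\{s\le r\}.\tag{3.7}$$

By (3.6) and (3.7), the graph criterion applies at each $x\in M$ with radius $c'|x|$. Thus $|A|\le C/|x|$.

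Finally, taking a product with $\mathbb R^{n-7}$ preserves the positive Jacobi field and the other properties asserted for the product. This proves Theorem A. ∎

## 4. An entire solution in high dimensions

Put $q=n-2$ and $\lambda=1/q$, and set
$$R=r^2,\qquad T=\lambda s^2,\qquad X=R-T.$$

**Proposition 4.1.** *There are constants $k,C_1>0$, independent of $q$, with the following property. For all large $q$ there are $a\in(0,\frac12)$ and a solution $u=u(r,s)$ on $\Pi$ such that*
$$u_s\le0,\qquad |ru_r+su_s|\le C_1,\tag{4.1}$$
$$\big|ku-\operatorname{arsinh}\big(X(1+R+T)^a\big)\big|\le C_1.\tag{4.2}$$

*Proof.* For $(k^2,\lambda)$ near $(0,0)$, let $a=a(k^2,\lambda)$ be the small root of
$$a-\lambda(1+2a+2a^2)=\tfrac12k^2(1+\lambda).\tag{4.3}$$
It depends smoothly on $(k^2,\lambda)$. It is positive for $k>0$ and $\lambda\ge0$, and $a(k^2,0)=k^2/2$.

Introduce a homogenizing variable $Z$, and define
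$$\Lambda=R+T+Z,\qquad S=\tfrac3{10}(X-Z)^2+\tfrac1{20}Z^2,\qquad \Phi^\pm=\Lambda^aX\pm\Lambda^{a-1}S .$$
The barriers are
$$u_\pm=k^{-1}\operatorname{arsinh}\Phi^\pm(R,T,1).$$
Clearly $u_-\le u_+$. Steps 1–3 show that $Qu_-\ge0\ge Qu_+$ if we fix $k$ small and then take $\lambda$ small. Write $\Phi=\Phi^\pm$ and $\partial=\partial_R+\partial_T$.

**Step 1: reduction to a compact set.** By (2.2), $Qu_\pm$ is a positive multiple of
$$R\,\mathcal H\Phi-k^2\Phi|D\Phi|^2+k^2(1+\Phi^2)\mathcal K\Phi.\tag{4.4}$$
The chain rule gives
$$|D\Phi|^2=4R\Phi_R^2+4\lambda T\Phi_T^2,$$
$$\mathcal K\Phi=4R\Phi_{RR}+6\Phi_R+2(1+\lambda)\Phi_T+4\lambda T\Phi_{TT},$$
$$\mathcal H\Phi=2|D\Phi|^2\,\partial\Phi+8\lambda\Phi_R\Phi_T(R\Phi_R+T\Phi_T)+16\lambda RT\,\Gamma,$$
where
$$\begin{aligned}\Gamma&=\Phi_T^2\Phi_{RR}-2\Phi_R\Phi_T\Phi_{RT}+\Phi_R^2\Phi_{TT}\\&=\Phi_R^2\,\partial^2\Phi-2\Phi_R\,(\partial\Phi)(\partial\Phi_R)+(\partial\Phi)^2\Phi_{RR}.\end{aligned}$$
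We use these formulas as definitions for all $Z$, and also for $\lambda=0$.

The term $k^2\mathcal K\Phi$ in (4.4) is homogeneous of degree $a$ in $(R,T,Z)$. All the other terms have degree $2+3a$. So (4.4), divided by $\Lambda^{2+3a}$, equals the value of
$$E_{k,\lambda}=R\,\mathcal H\Phi-k^2\Phi|D\Phi|^2+k^2(\vartheta Z^2+\Phi^2)\mathcal K\Phi$$
at the point $(R,T,1)/\Lambda$, with $\vartheta=\Lambda^{-2a}\in[1/\Lambda,1]$. It therefore suffices to prove $\mp E_{k,\lambda}\ge0$ on the compact set
$$\mathcal T=\{R,T,Z\ge0,\quad R+T+Z=1,\quad Z\le\vartheta\le1\}.$$

On $\mathcal T$ we have $R=(1+X-Z)/2$ and $T=(1-X-Z)/2$. Thus $E_{k,\lambda}$ is a polynomial in $(X,Z,\vartheta)$ of bounded degree, with coefficients smooth in $(k^2,\lambda)$.

**Step 2: cancellation at $X=Z=0$.** Write $O_i$ for a polynomial all of whose monomials have degree at least $i$ in $(X,Z)$. Since $\partial X=\partial Z=0$ and $\partial\Lambda=2$, on $\mathcal T$ we have
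$$\Phi=X+O_2,\qquad \Phi_R=1+O_1,\qquad \Phi_T=-1+O_1,$$
$$\partial\Phi=2aX+O_2,\qquad \partial^2\Phi=4a(a-1)X+O_2,\qquad \partial\Phi_R=2a+O_1 .$$
It follows that
$$|D\Phi|^2=2(1+\lambda)+O_1,\qquad \Gamma=-4a(1+a)X+O_2,$$
$$R\Phi_R+T\Phi_T=X\Phi_R+T\,\partial\Phi=(1+a)X+O_2 .$$
Therefore
$$E_{k,\lambda}=\big\{4[a-\lambda(1+2a+2a^2)]-2k^2(1+\lambda)\big\}X+O_2 .$$
The coefficient of $X$ vanishes by (4.3). Since $S$ is positive definite in $(X,Z)$, we conclude that on $\mathcal T$
$$|E_{k,0}-E_{0,0}|\le Ck^2S,\qquad |E_{k,\lambda}-E_{k,0}|\le C\lambda S.\tag{4.5}$$

**Step 3: the sign.** First take $a=\lambda=0$, and put $d=X-Z=2R-1\in[-1,1]$. On $\mathcal T$,
$$\partial\Phi=\mp2S,\qquad \Phi_R=1\pm\Big(\tfrac3{10}(2d-d^2)-\tfrac1{20}Z^2\Big)\ge\tfrac1{20},$$
$$\Phi^-_T=-1+\tfrac3{10}(2d+d^2)+\tfrac1{20}Z^2\le-\tfrac1{20}.\tag{4.6}$$

On the face $R=0$ we have $S\ge\frac3{10}$, $\Phi_R^+\le\frac1{10}$ and $\mathcal K\Phi=4(\Phi_R\mp S)$. So $\mp\partial\Phi>0$ and $\mp\mathcal K\Phi>0$ there. Also $\vartheta Z^2+\Phi^2>0$ on this face: we have $\vartheta\ge Z$, and $\Phi=-1\pm\frac3{10}$ when $Z=0$.

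Now
$$E_{k,0}=8R^2\Phi_R^2\,\partial\Phi+k^2\big[(\vartheta Z^2+\Phi^2)\mathcal K\Phi-4R\Phi\Phi_R^2\big].$$
By continuity and compactness, there are $R_0,c>0$ such that, for all small $k$,
$$\mp E_{k,0}\ge ck^2\qquad\text{on }\mathcal T\cap\{R\le R_0\}.$$
On $\mathcal T\cap\{R\ge R_0\}$ we have
$$\mp E_{0,0}=16R^2\Phi_R^2S\ge R_0^2S/25 .$$
By the first inequality in (4.5), we can fix a small $k>0$ such that $\mp E_{k,0}\ge c'S$ on all of $\mathcal T$, with $c'>0$. The second inequality then gives $\mp E_{k,\lambda}\ge0$ for all small $\lambda$.

By (4.6) and homogeneity, we may also assume that $\Phi_T^-<0$ everywhere. Thus $\partial_su_-\le0$.

**Step 4: conclusion.** Set $Z=1$. Then $S\le\frac35X^2+1$ and $|X|\le\Lambda$, so
$$|\Phi^\pm-\Lambda^aX|\le\tfrac35\Lambda^a|X|+1.$$
Hence both barriers satisfy (4.2), and $\sqrt{1+\Phi^2}\asymp1+\Lambda^a|X|$.

By Euler's identity,
$$(r\partial_r+s\partial_s)\Phi=2(1+a)\Phi-2\Phi_Z,$$
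and $|\Phi_Z|\le C\Lambda^{a-1}(1+|X|)$. So $|(r\partial_r+s\partial_s)u_-|\le C_1$, with $C_1$ independent of $q$.

Now apply Proposition 2.3. Statement 2 gives $u_s\le0$. Statement 1, used for every $t>0$ with $c=C_1|\log t|$, gives the second inequality in (4.1). ∎

## 5. Proof of Theorem B

Extend the solution of Proposition 4.1 by Lemma 2.4, and let $M=\iota(\mathbb R^n)$. From now on $r$ ranges over $\mathbb R$. Formulas (2.1), (4.1) and (4.2) remain valid. The hypersurface $M$ is minimal and properly embedded, hence complete. Each $M\cap B_\rho$ is the image of a round ball under $\iota$.

The rotational Jacobi field $r/W$ now changes sign, so it no longer proves stability. We use the translational Jacobi fields instead. By (2.1), the $\mathbb C$-component of $\nu$ is $i\sigma e^{i\alpha}$, where
$$\sigma=\frac{\sqrt{1+r^2u_r^2}}W\in(0,1],\qquad \alpha=u+\beta,\qquad \beta=\arctan(ru_r).$$
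These are smooth real functions on $M$. From (4.1) we get
$$-\arctan C_1\le\beta<\frac\pi2,\qquad s|u_s|\le(C_1+1)\sqrt{1+r^2u_r^2}.\tag{5.1}$$
In particular, $\beta$ stays in a fixed interval of length less than $\pi$.

### 5.1. Two estimates uniform in the dimension

**Lemma 5.1.** *There is $\sigma_0>0$, independent of $q$, such that $\sigma\ge\sigma_0$.*

*Proof.* At $r=0$ we have $\sigma=1$. Where $0<|r|\le s$, the claim follows from (5.1). By symmetry, it remains to consider a point $(r_0,y_0)$ with $|y_0|<r_0$.

Take $b=1/8$ in Lemma 2.2. For $q\ge16$ we have $T\le r_0^2/4$ on the corresponding set. So $r_0^2/2\le X\le2r_0^2$ and $1+R+T\asymp1+r_0^2$ there. By (4.2), the oscillation of $u$ on this set is bounded independently of $q$ and of the point. Hence $W(r_0,y_0)\le C$, and $\sigma\ge1/W$. ∎

**Lemma 5.2.** *The quantity $\varepsilon_q=q^{-1}\sup_M|x|\,|\nabla u|$ tends to $0$ as $q\to\infty$.*

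*Proof.* The form of the induced metric gives $|\nabla u|\le\min(|Du|,1/|r|)$.

Suppose the lemma fails. Then for some $\epsilon>0$ and a sequence $q\to\infty$ there are points at which $|x||\nabla u|\ge\epsilon q$. At these points $|r|\le|x|/(\epsilon q)$, so $s/|x|\to1$.

Dilate so that $s=q$ at the chosen point. This preserves (5.1). For large $q$, the chosen point then satisfies
$$|r|\le2/\epsilon,\qquad |Du|\ge\epsilon/2.\tag{5.2}$$

Consider the profile surface
$$\mathcal S_q=\{(re^{iu(r,s)},\,s-q):r\in\mathbb R,\ s>0\}\subset\mathbb C\times\mathbb R=\mathbb R^3 .$$
It is properly embedded in $\{x_3>-q\}$. The vertical component of its unit normal is $\nu_3=-ru_s/W$. Minimality of $M$ says that
$$\operatorname{div}_{\mathcal S_q}\nu=-\frac{q}{q+x_3}\,\nu_3.\tag{5.3}$$
Equivalently, $\mathcal S_q$ is minimal for the metric $(1+x_3/q)^q|dx|^2$. These metrics converge smoothly on compact sets. By (5.1), $|\nu_3|\le(C_1+1)|r|/s$, so $\nu_3\to0$ uniformly on bounded sets.

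We claim that the second fundamental form of $\mathcal S_q$ tends to zero uniformly on bounded sets. Observe that a Euclidean minimal surface with $\nu_3\equiv0$ is flat. If the curvatures were unbounded on some bounded set, the usual point selection and rescaling would produce a nonflat Euclidean minimal surface with $\nu_3\equiv0$, which is impossible. So the curvatures are locally bounded. Local graphical pieces therefore subconverge smoothly. Each limit has $\nu_3\equiv0$ and is Euclidean minimal by (5.3), so it is flat. This proves the claim.

It follows that the curvature $\varkappa$ of the plane curve $r\mapsto re^{iu(r,q)}$ tends to zero uniformly on $|r|\le2/\epsilon$. This curve has tangent angle $u+\beta$ and speed $1/\cos\beta$, so
$$(r\sin\beta)_r=r\varkappa .$$
Hence $|\sin\beta|\le\frac12|r|\sup|\varkappa|$, and $u_r=r^{-1}\tan\beta\to0$ uniformly on this interval. By (5.1), $u_s\to0$ there as well. This contradicts (5.2). ∎

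### 5.2. Stability

In this subsection all constants are independent of $q$.

The function $\sigma e^{i\alpha}$ solves the Jacobi equation. Separating real and imaginary parts gives
$$\Delta\sigma+|A|^2\sigma=\sigma|\nabla\alpha|^2,\qquad \operatorname{div}_M(\sigma^2\nabla\alpha)=0.\tag{5.4}$$
For $\phi\in C_c^\infty(M)$ put
$$\mathcal E=\int_M\sigma^2|\nabla\phi|^2,\qquad \mathcal I=\int_M\sigma^2|\nabla\alpha|^2\phi^2 .$$
The first equation in (5.4) gives
$$\int_M|\nabla(\sigma\phi)|^2-|A|^2(\sigma\phi)^2=\mathcal E-\mathcal I .$$
Since $\sigma>0$, it suffices to prove $\mathcal I\le\mathcal E$.

On $M$ we have $\operatorname{div}_M(x/|x|^2)\ge(n-2)/|x|^2$. Multiply by $\phi^2$, integrate by parts using minimality, and apply the Cauchy–Schwarz inequality. This gives the Hardy inequality (cf. [C])
$$q^2\int_M\frac{\phi^2}{|x|^2}\le4\int_M|\nabla\phi|^2 .$$
Together with Lemmas 5.1 and 5.2, it yields
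$$\int_M\sigma^2|\nabla u|^2\phi^2\le4\sigma_0^{-2}\varepsilon_q^2\,\mathcal E.\tag{5.5}$$

By (5.1) there are $\kappa>1$, $\beta_0\in\mathbb R$ and $b_0<\pi/2$, depending only on $C_1$, such that $\kappa|\beta-\beta_0|\le b_0$. The function
$$\psi=\kappa\tan\big(\kappa(\beta-\beta_0)\big)$$
is then uniformly bounded, and
$$\nabla\psi=(\kappa^2+\psi^2)(\nabla\alpha-\nabla u).$$
Testing the second equation in (5.4) with $\psi\phi^2$ gives
$$0=\int_M\sigma^2\Big[(\kappa^2+\psi^2)\big(|\nabla\alpha|^2-\nabla\alpha\cdot\nabla u\big)\phi^2+2\psi\phi\,\nabla\alpha\cdot\nabla\phi\Big].$$
We have $2\psi\phi\,\nabla\alpha\cdot\nabla\phi\ge-\psi^2\phi^2|\nabla\alpha|^2-|\nabla\phi|^2$. Using this, the Cauchy–Schwarz inequality and (5.5), we obtain
$$\kappa^2\,\mathcal I\le\mathcal E+C\varepsilon_q\sqrt{\mathcal I\,\mathcal E}.$$
If $\mathcal I>\mathcal E$, this forces $\kappa^2\le1+C\varepsilon_q$. That is false for large $q$, by Lemma 5.2. Hence $M$ is stable for all large $q$.

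### 5.3. Curvature and volume

Fix such a $q$. Constants may now depend on it.

**Curvature.** By Lemma 5.2, $|\nabla u|\le C/|x|$. Combine this with (5.1), and take $c>0$ small. On the intrinsic ball of radius $c|x_0|$ about any $x_0\ne0$, the angle $\alpha=u+\beta$ then stays in an interval of length at most $\pi-c$. Since $\sigma\ge\sigma_0$, the graph criterion applies, with $e\in\mathbb C\times\{0\}$. Thus $|A|\le C/|x|$. As $M$ is smooth and proper, $|A|\le C/(1+|x|)$.

**Lower volume bound.** We have
$$\operatorname{Vol}(M\cap B_\rho)=\int_{r^2+|y|^2<\rho^2}W\,dr\,dy,\qquad W\ge|ru_r|.$$
Let $\rho$ be large and $\rho/4\le s\le\rho/2$. As $r$ runs from $s/(2\sqrt q)$ to $2s/\sqrt q$, the quantity $X$ runs from $-3T/4$ to $3T$. By (4.2), $u$ increases by at least $c\log\rho$. So $\int W\,dr\ge c\rho\log\rho$ over this interval. Integrating in $y$ gives
$$\operatorname{Vol}(M\cap B_\rho)\ge c\rho^n\log\rho.$$

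**Upper volume bound.** Let $\eta\ge0$ be a cutoff function on $\mathbb R^n$ that equals $1$ on the ball of radius $\rho$, is supported in the ball of radius $2\rho$, and has $|D\eta|\le2/\rho$. By (4.2), $|u|\le C\log\rho$ on its support. Testing $Qu=0$ with $\eta u$ gives
$$\int\eta\,\frac{r^2|Du|^2}W\le\int|u|\,|r|\,|D\eta|\le C\rho^n\log\rho .$$
Since $W\le1+r^2|Du|^2/W$, the upper bound follows. This proves Theorem B. ∎
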